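\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\renewcommand{\O}{\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[Blow-up on the boundary]{Contact between the blow-up set and the boundary in the semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation
$$u_t=\Delta u+|u|^{p-1}u,\qquad p>1,$$
with zero Dirichlet data in a uniformly smooth domain of $\R^n$. We prove that a blow-up point can lie on the boundary only if $p=\frac{k+2}{k-2}$ for an integer $3\le k\le n$, and that $k=n$ is impossible when $n\ge5$. Nothing is assumed about the sign of $u$, the blow-up rate or the convexity of the domain. Together with an example of del Pino, Musso and Wei, this determines the exponents that allow boundary blow-up, apart from $p=\frac73,3,5$.
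\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
Let $n\ge2$, $p>1$, $u_0\in L^\infty(\O)$, and let $u$ be the classical solution of
\begin{equation}\label{eq:problem}
\begin{cases}
u_t=\Delta u+|u|^{p-1}u&\text{in }\O\times(0,T),\\
u=0&\text{on }\pa\O\times(0,T),\\
u(\cdot,0)=u_0,
\end{cases}
\end{equation}
where $T\le\infty$ is the maximal time of existence in $L^\infty$. The domain $\O\subset\R^n$ may be unbounded, but it is always \emph{uniformly $C^3$}. That is, in a ball of fixed radius around each boundary point, it is the region above a graph over the tangent plane, with a fixed bound on the $C^3$ norm. We extend $u$ by zero outside $\O$ and write
$$
\alpha=\frac2{p-1},\qquad k=2\alpha+2,\qquad\text{so that}\qquad p=\frac{k+2}{k-2}.
$$
Thus $k>2$ is a real number, and $k=n$ corresponds to the Sobolev exponent.

If $T<\infty$, a point $a\in\overline\O$ is a \emph{blow-up point} if $u$ is unbounded in every neighborhood of $(a,T)$. It is an old question when the boundary condition keeps such points away from $\pa\O$. Our main result says that it does so for all but finitely many exponents.

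\begin{theorem}\label{thm:main}
Suppose that $T<\infty$ and that $a\in\pa\O$ is a blow-up point. Then:
\begin{enumerate}
\item $k$ is an integer and $3\le k\le n$.
\item If $n\ge5$, then $k\le n-1$.
\item The singularity reaches $\pa\O$ tangentially in the parabolic scaling. More precisely, as $t\to T$ we have $(T-t)^{\frac1{p-1}}\|u(\cdot,t)\|_{L^\infty}\to\infty$, while
$$(T-t)^{\frac1{p-1}}u(a+y\sqrt{T-t},t)\to0$$
locally uniformly for $y$ outside the hyperplane tangent to $\pa\O$ at $a$.
\end{enumerate}
\end{theorem}

Away from the exponents in (1) there is a uniform estimate, which also covers global solutions.

\begin{theorem}\label{thm:uniform}
Suppose that $k\notin\{3,\dots,n\}$, and that $T<\infty$ or $\O$ is bounded. Then there are $\delta,C>0$ such that
$$|u(x,t)|\le C\qquad\text{if }\dist(x,\pa\O)<\delta,\quad 0<t<T.$$
If $\O$ is bounded, then $\delta$ and $C$ depend only on $\O$, $p$ and a bound for $\|u_0\|_{L^\infty}$.
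\end{theorem}

The exceptional exponents do occur. For each $d\ge7$, del Pino, Musso and Wei \cite{DMW} constructed a smooth bounded domain $\O_d\subset\R^d$ and a positive solution with $p=\frac{d+1}{d-3}$, that is $k=d-1$, which blows up in finite time on a circle in $\pa\O_d$. This function also solves \eqref{eq:problem} in $\O_d\times\R^{n-d}$. Theorem \ref{thm:main} therefore gives the following characterization.

\begin{corollary}\label{cor:iff}
Let $p\notin\{\frac73,3,5\}$. Boundary blow-up occurs in some uniformly $C^3$ domain of $\R^n$ if and only if $p=\frac{k+2}{k-2}$ for an integer $k$ with $6\le k\le n-1$.
\end{corollary}

\begin{remark}
We do not decide whether boundary blow-up occurs for $p=5$, $n\ge3$, for $p=3$, $n\ge4$, or for $p=\frac73$, $n\ge6$. Nor do we determine which domains allow it at the exceptional exponents.
\end{remark}

\subsection{Known results}
For positive solutions in bounded convex domains, Friedman and McLeod \cite{FM} excluded boundary blow-up by moving planes. Giga and Kohn \cite{GK85,GK87,GK89} introduced the weighted energy used below, and excluded boundary blow-up for subcritical $p$ under a star-shapedness condition on the domain.

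Without such geometric conditions, the results known to us go through the \emph{type I} bound $\|u(\cdot,t)\|_{L^\infty}\le C(T-t)^{-1/(p-1)}$. Fujishima and Ishige \cite{FI} excluded boundary blow-up for non-negative solutions satisfying it. The bound holds for subcritical $p$: see Quittner \cite{Q} for positive solutions, and Miura, Takahashi and Zhanpeisov \cite{MTZ} for sign-changing solutions in non-convex domains. It can fail for critical and supercritical $p$, as it does in \cite{DMW}. We know of no earlier result that excludes boundary blow-up in general domains for any $p\ge\frac{n+2}{n-2}$.

Our strategy comes from the work of Bazarganzadeh and Lindgren \cite{BL} on a two-phase free boundary problem. They combine a growth estimate, non-degeneracy, a monotonicity formula centered on the fixed boundary and a classification of homogeneous solutions in a half-plane. They conclude that two-phase points never reach the fixed boundary, and that the rest of the free boundary reaches it tangentially. Here the blow-up set takes the place of the free boundary. Since our rescalings are not compact in the energy space, the classification has to include the energy lost in the limit.

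Several other ideas are borrowed. Pohozaev identities for self-similar or homogeneous solutions in a half-space appear in \cite{GK87} and \cite{DFP}. Almost monotonicity formulas in non-convex domains were obtained in \cite{MT,MTZ}; we prove the version that we need. Defect measures were used by Lin \cite{Lin} for harmonic maps. Wang and Wei \cite{WW1,WW2} used Marstrand's theorem to show that, in the interior, they vanish for the present nonlinearity unless $k$ is an integer. The second moment of the energy, which we use when $k=n$, plays a similar role for Ginzburg--Landau vortices in \cite{BOS}.

\subsection{Organization of the paper}
\begin{itemize}
\item Section 2 introduces the rescalings and the basic identities.
\item Section 3 contains the monotonicity formula and the optimal growth of the energy, up to the boundary.
\item Section 4 contains non-degeneracy, the description of self-similar limits in a half-space and a decay estimate.
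\item Section 5 contains the proofs of the two theorems.
\end{itemize}

\section{Similarity variables and the notion of blow-ups}

We write $\R^n_+=\{x_1>0\}$ and $\Pi=\{x_1=0\}$, and $\nu$ denotes the outer unit normal of the domain at hand. The normal of $\O$ extends to a vector field $\bar\nu$ with bounded $C^1$ norm, and
\begin{equation}\label{eq:ext}
(x-x_0)\cdot\nu(x)\ge-C|x-x_0|^2\qquad\text{for }x\in\pa\O,\ x_0\in\overline\O.
\end{equation}
Parabolic estimates up to the boundary hold uniformly in $\O$ and in its dilations by factors larger than one. In particular $u$, $\nabla u$, $D^2u$ and $u_t$ are bounded on compact time intervals in $(0,T)$. We put
$$e(u)=\tfrac12|\nabla u|^2-\tfrac1{p+1}|u|^{p+1},$$
and note that $\frac12-\frac1{p+1}=\frac1k$ and $\frac1{p+1}=\frac\alpha k$.

Given a center $z=(x_0,t_0)$ with $x_0\in\overline\O$ and $t_0\le T$, define
$$
u_{z,r}(x,t)=r^\alpha u(x_0+rx,t_0+r^2t),\qquad w(y,r)=u_{z,r}(y,-1).
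$$
A dot stands for $r\pa_r$, so that
\begin{equation}\label{eq:Lambda}
\dot w=(\Lambda u_{z,r})(\cdot,-1),\qquad\text{where}\quad\Lambda v=\alpha v+x\cdot\nabla v+2tv_t.
\end{equation}
Let $\rho=e^{-|y|^2/4}$ and $\tilde e=e(w)+\frac\alpha4w^2$. In $(\O-x_0)/r$ we have
$$
\rho^{-1}\dv(\rho\nabla w)-\tfrac\alpha2w+|w|^{p-1}w=-\tfrac12\dot w.
$$
The boundary of this domain, denoted by $\pa$, moves with velocity $-y$. On it $w=0$ and $\dot w=y\cdot\nabla w$. Let $\zeta$ be a function and $X$ a vector field, both $C^1$ and of polynomial growth together with their derivatives. Multiplying the equation by $\dot w\zeta\rho$, $(X\cdot\nabla w)\rho$ and $w\zeta\rho$ gives
\begin{gather}
r\frac{d}{dr}\int\tilde e\zeta\rho=\frac12\int\dot w^2\zeta\rho-\int\dot w\,\nabla w\cdot\nabla\zeta\,\rho+\frac12\int_\pa|\nabla w|^2(y\cdot\nu)\zeta\rho,\label{eq:id1}\\
\int\big(\tilde e\dv(\rho X)-\rho\,\nabla w\cdot DX\nabla w\big)+\frac12\int_\pa|\nabla w|^2(X\cdot\nu)\rho=-\frac12\int\dot w\,(X\cdot\nabla w)\rho,\label{eq:id2}\\
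\int\big(|\nabla w|^2+\tfrac\alpha2w^2-|w|^{p+1}\big)\zeta\rho=\frac12\int\dot ww\zeta\rho-\int w\,\nabla w\cdot\nabla\zeta\,\rho.\label{eq:id3}
\end{gather}
The Giga--Kohn energy and its dissipation are
$$
W(r)=W(r,z,u)=\int\tilde e\rho,\qquad D(r)=D(r,z,u)=\frac12\int\dot w^2\rho.
$$
We measure the size of $u$ at scale $r$ by
$$
N(t_0,r)=\sup_{x_0\in\overline\O}r^{k-n-2}\int_{t_0-4r^2}^{t_0-r^2}\int_{B_r(x_0)}\big(|\nabla u|^2+|u|^{p+1}+r^2u_t^2\big)\,dx\,dt.
$$
The constant $R_0=R_0(\O,p)\le\frac12$ below is fixed in Proposition \ref{prop:growth}.

\begin{definition}
For $0<R\le R_0$ and $M\ge1$, the class $P_R(M)$ consists of the solutions of \eqref{eq:problem} such that $T>8R^2$, $|u|\le M$ for $t\le8R^2$, and
$$N(t_0,R)\le M\qquad\text{for all }t_0\in[5R^2,T).$$
\end{definition}

\begin{definition}
Let $u_j\in P_R(M)$ have existence times $T_j$. Let $z_j=(a_j,t_j)$ with $a_j\in\pa\O$ and $8R^2\le t_j\le T_j$, and let $r_j\to0$. We call $v_j=(u_j)_{z_j,r_j}$ a \emph{blow-up sequence}. We always rotate it so that $\nu(a_j)=-e_1$; the rescaled domains then converge to $\R^n_+$ locally in $C^2$. The sequence is
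\begin{enumerate}
\item \emph{vanishing} if $v_j\to0$ in $L^2_{\rm loc}(\R^n\times(-\infty,0))$,
\item \emph{asymptotically self-similar} if $\int_{1/L}^LD(r,0,v_j)\frac{dr}r\to0$ for every $L>1$.
\end{enumerate}
\end{definition}

\section{Optimal growth}

We first check that the solutions in our theorems belong to one of these classes.

\begin{lemma}\label{lem:class}
If $T<\infty$ or $\O$ is bounded, then $u\in P_R(M)$ for some $R$ and $M$. If $\O$ is bounded, these depend only on $\O$, $p$ and a bound for $\|u_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
By comparison with the ODE, we can choose $R\le R_0$ so that $T>9R^2$ and $|u|\le\|u_0\|_{L^\infty}+1$ for $t\le9R^2$. The quantities $N(t_0,R)$ involve only times in $[R^2,T-R^2]$. This settles the case $T<\infty$.

If $\O$ is bounded, let $J(t)=\int e(u)$ and $Y(t)=\int u^2$. Then $J(R^2)\le C$ and
$$
J'=-\int u_t^2,\qquad Y'=-4J+\frac4k\int|u|^{p+1}\ge-4J+cY^{\frac{p+1}2}.
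$$
If $Y$ or $-J$ exceeded a suitable constant at a time $t\in[R^2,T-R^2)$, then $Y$ would become infinite before $t+R^2$. Hence $Y+|J|\le C$ on this interval. Integrating the two identities in time gives the bound for $N(t_0,R)$.
\end{proof}

In a non-convex domain the boundary term in \eqref{eq:id1} has no sign. We absorb it by considering all centers $x_0$ at once.

\begin{proposition}[Growth and monotonicity]\label{prop:growth}
There are $R_0$ and $C$, depending only on $\O$ and $p$, with the following property. If $u\in P_R(M)$, $x_0\in\overline\O$, $t_0\in[5R^2,T)$ and $0<r\le R$, then
\begin{gather}
N(t_0,r)\le CM,\qquad\int_r^{2r}\int_\pa|\nabla w(y,s)|^2(1+|y|^2)\rho\,\frac{ds}s\le CM,\label{eq:growth}\\
\int_0^rD(s)\frac{ds}s\le W(r)+CMr,\qquad W(r)\le CM.\label{eq:mono}
\end{gather}
The same holds for $t_0=T$ if $T<\infty$.
\end{proposition}

\begin{proof}
The last assertion follows by letting $t_0\uparrow T$, so we fix $t_0<T$. Since $u$ and its derivatives are bounded on $[R^2,t_0]$, the number $N_*=1+\sup_{r\le R}N(t_0,r)$ is finite. For the same reason $W(r)$ and $I(r)=\int w^2\rho$ tend to zero as $r\to0$.

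\noindent{\bf Step 1: The boundary term.} Let $B(r)=\int_\pa|\nabla w|^2(1+|y|^2)\rho$. Taking $X=(1+|y|^2)\bar\nu(x_0+ry)$ in \eqref{eq:id2} gives
$$
B(r)\le C\int\big(|\nabla w|^2+w^2+|w|^{p+1}+\dot w^2\big)(1+|y|)^3\rho.
$$
We use \eqref{eq:Lambda} and $w^2\le1+|w|^{p+1}$, and cover the domain by unit balls. By the decay of $\rho$,
\begin{equation}\label{eq:B}
\int_r^{2r}B(s)\frac{ds}s\le CN_*\qquad\text{for }r\le R.
\end{equation}
By \eqref{eq:ext} we have $y\cdot\nu\ge-Cr|y|^2$, so \eqref{eq:id1} with $\zeta=1$ yields $\dot W\ge D-CrB$. Summing \eqref{eq:B} over dyadic scales, we obtain
\begin{equation}\label{eq:almost}
\int_{r_1}^{r_2}D\frac{ds}s\le W(r_2)-W(r_1)+CN_*r_2,\qquad0\le r_1<r_2\le2R,
\end{equation}
where $W(0)=0$.

\noindent{\bf Step 2: Absorption.} Since $N(t_0,R)\le M$, the same covering shows that $W(r_2)\le CM$ for some $r_2\in(R,2R)$. Put $Q=C(M+N_*R)$ with $C$ large. Then \eqref{eq:almost} gives
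$$|W|\le Q\quad\text{on }(0,R],\qquad\int_0^RD\frac{ds}s\le Q.$$
By \eqref{eq:id3} with $\zeta=1$ and H\"older's inequality,
$$
\dot I=8W-\frac8k\int|w|^{p+1}\rho\le8Q-cI^{\frac{p+1}2}.
$$
As $I(0+)=0$, it follows that $I\le CQ^{2/(p+1)}\le CQ$ on $(0,R]$.

Let $r\le R/2$. Integrating the identity for $\dot I$ gives $\int_r^{2r}\int|w|^{p+1}\rho\frac{ds}s\le CQ$. The bound on $W$ gives the same estimate for $|\nabla w|^2$. The bound on $D$ and \eqref{eq:Lambda} then control the time derivative on $B_1$. Since $x_0$ is arbitrary, $N(t_0,r)\le CQ$.

For $R/2<r\le R$ we have $N(t_0,r)\le C(N(t_0,R/2)+N(t_0,R))$. Altogether $N_*\le C(M+N_*R)$, and so $N_*\le CM$ if $R_0$ is small. All the assertions follow.
\end{proof}

In particular, a blow-up sequence satisfies
\begin{equation}\label{eq:morrey}
\int_{t-4s^2}^{t-s^2}\int_{B_s(x)}\big(|\nabla v_j|^2+|v_j|^{p+1}+s^2|\pa_tv_j|^2\big)\le CMs^{n+2-k}
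\end{equation}
for all $x\in\R^n$, $t\le0$ and $s>0$, once $j$ is large in terms of $t$ and $s$.

\section{Technical tools}

From now on constants may depend on $\O$, $p$ and $M$. Let $v_j$ be a vanishing blow-up sequence. By \eqref{eq:morrey}, a subsequence of $|\nabla v_j|^2dx\,dt$ converges to a Radon measure $\mu$ on $\R^n\times(-\infty,0)$. We always pass to such a subsequence and call $\mu$ the \emph{defect measure}. Testing the equation with $v_j$ times a cut-off function shows that
\begin{equation}\label{eq:defect}
|v_j|^{p+1}dx\,dt\rightharpoonup\mu,\qquad e(v_j)\,dx\,dt\rightharpoonup\mu/k.
\end{equation}

\subsection{Non-degeneracy}
A point of $\R^n\times(-\infty,0]$ is \emph{regular} if it has a neighborhood $U$ with $\limsup_j\sup_{U\cap\{t<0\}}|v_j|<\infty$. Otherwise it is \emph{singular}. Near a regular point, $v_j\to0$ uniformly by parabolic estimates, and $\mu=0$ by \eqref{eq:defect}. The next lemma is a quantitative converse.

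\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
There are $A\ge1$ and $c>0$ such that, if $(x_0,t_0)$ is a singular point of a vanishing blow-up sequence, then
$$
\mu\big(\overline{B_{As}(x_0)}\times[t_0-4s^2,t_0-s^2]\big)\ge cs^{n+2-k}\qquad\text{for all }s>0.
$$
In particular, $\spt\mu$ is the set of singular points with $t_0<0$.
\end{lemma}

\begin{proof}
Along a subsequence there are points $q_j\to(x_0,t_0)$, at negative times, such that $\lambda_j=|v_j(q_j)|^{-1/\alpha}\to0$. If the backward parabolic cylinder of radius $\lambda_j$ at $q_j$ contains a point where $|v_j|>2|v_j(q_j)|$, we replace $q_j$ by that point and repeat. The radii decrease geometrically, so the total displacement tends to zero. The process stops because $v_j$ is bounded up to the time of the first point.

We may thus assume that $V_j=(v_j)_{q_j,\lambda_j}$ satisfies
$$|V_j(0,0)|=1,\qquad|V_j|\le2\quad\text{in }B_1\times(-1,0].$$
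Parabolic estimates up to the boundary bound $\nabla V_j$ and $\pa_tV_j$ in a smaller cylinder. Hence $|\Lambda V_j|\ge\alpha/2$ in a backward cylinder of fixed size, and
$$\int_0^{\lambda_j}D(r,q_j,v_j)\frac{dr}r\ge\e_0(\O,p)>0.$$
By \eqref{eq:mono}, $W(r,q_j,v_j)\ge\e_0-CMrr_j\ge\e_0/2$ for $r\in[s,2s]$ and $j$ large. With $w_j$ denoting $v_j$ in the similarity variables centered at $q_j$, this gives
$$
\int_s^{2s}\int\Big(\frac12|\nabla w_j|^2+\frac\alpha4w_j^2\Big)\rho\,dy\,\frac{dr}r\ge\frac{\e_0}2\log2.
$$
By \eqref{eq:growth}, the region $|y|>A/2$ contributes at most half of the right-hand side if $A$ is large, independently of $s$. In the remaining region the integral of $w_j^2$ tends to zero. We return to the variables $(x,t)$ and let $j\to\infty$.
\end{proof}

\subsection{Self-similar limits in a half-space}
We shall use Marstrand's theorem \cite[Theorem 14.10]{Mat}. It says that if $m>0$, $\sigma$ is a Radon measure on $\R^n$, and $\lim_{s\to0}s^{-m}\sigma(B_s(y))$ exists in $(0,\infty)$ for all $y$ in a set of positive $\sigma$-measure, then $m$ is an integer.

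\begin{proposition}\label{prop:class}
Let $v_j$ be an asymptotically self-similar blow-up sequence, and let $w_j$ denote $v_j$ in the similarity variables centered at the origin. Then:
\begin{enumerate}
\item The sequence is vanishing and, along a subsequence,
$$|\nabla w_j|^2dy\,\frac{dr}r\rightharpoonup\sigma\otimes\frac{dr}r,$$
where $\sigma$ is a Radon measure supported in $\Pi$.
\item If $\sigma\ne0$, then $k\in\{3,\dots,n\}$.
\item If $k=n$, then $\spt\sigma\subset\{0\}$.
\end{enumerate}
\end{proposition}

The measure in (1) is $\mu$ written in the variables $x=ry$, $t=-r^2$, up to a smooth positive factor.

\begin{proof}
\noindent{\bf Step 1: The energy collapses onto $\Pi$.} We drop the index $j$ for the moment. Taking $X=e_1$ in \eqref{eq:id2} and $\zeta=y_1$ in \eqref{eq:id3}, we find
\begin{gather*}
\int\tilde e\,y_1\rho-\int_\pa|\nabla w|^2\nu_1\rho=\int\dot w\,\pa_1w\,\rho,\\
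\int\big(|\nabla w|^2+\tfrac\alpha2w^2-|w|^{p+1}\big)y_1\rho=\frac12\int\dot ww\,y_1\rho-\frac14\int w^2y_1\rho.
\end{gather*}
Moreover,
$$k\tilde e=|\nabla w|^2+\tfrac\alpha2w^2+\alpha\big(|\nabla w|^2+\tfrac\alpha2w^2-|w|^{p+1}\big).$$
These three relations combine into
\begin{equation}\label{eq:key}
\int\Big(|\nabla w|^2+\frac\alpha4w^2\Big)y_1\rho-k\int_\pa|\nabla w|^2\nu_1\rho=\int\Big(k\,\pa_1w-\frac\alpha2y_1w\Big)\dot w\rho.
\end{equation}

Integrate \eqref{eq:key} against $dr/r$ over a compact interval in $(0,\infty)$. The right-hand side tends to zero, by the Cauchy--Schwarz inequality and \eqref{eq:morrey}. On the left, \eqref{eq:growth} shows that the contribution of $\{|y|>L\}$ is small for large $L$, uniformly in $j$. Inside $B_L$ we have $y_1\ge-o(1)$ in the domain, and $\nu_1<0$ on its boundary for large $j$. Therefore
$$\iint\big(|\nabla w_j|^2+w_j^2\big)y_1^+\rho\,dy\,\frac{dr}r\to0.$$
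Since $w_j$ is locally bounded in $L^{p+1}$, the sequence is vanishing. Its defect measure is supported in $\{x_1=0\}$.

Next, take $\zeta\in C_c^\infty(\R^n)$ in \eqref{eq:id1}. On the part of the boundary in $\spt\zeta$, $y\cdot\nu\to0$ uniformly. Thus the right-hand side tends to zero in $L^1_{\rm loc}(dr/r)$. In view of \eqref{eq:defect}, the limit measure has the product form stated in (1).

\noindent{\bf Step 2: The density of $\sigma$ exists.} Average $\nabla w_j\otimes\nabla w_j$ in $r$ against a smooth probability density with compact support in $(0,\infty)$. Along a subsequence, the averages converge to $\mathcal A\sigma$, where $\mathcal A(y)$ is a non-negative symmetric matrix of trace one.

Let $X\in C_c^1(\R^n;\R^n)$ satisfy $X_1=0$ on $\Pi$. Then $X\cdot\nu\to0$ uniformly on the rescaled boundaries. By \eqref{eq:growth}, the boundary term in \eqref{eq:id2} disappears in the limit, and we obtain
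\begin{equation}\label{eq:stat}
\int\Big(\dv X-\frac12y\cdot X-k\,\mathcal A:DX\Big)\rho\,d\sigma=0.
\end{equation}
Fix $y_0\in\Pi$ and a smooth non-increasing function $\chi$ which equals one near zero and vanishes on $[1,\infty)$. For $s<1$, put
$$X=(y-y_0)\chi(|y-y_0|/s),\qquad F(s)=\int\chi(|y-y_0|/s)\rho\,d\sigma.$$
Since $\mathcal A\ge0$ and $\chi'\le0$, we have $\mathcal A:DX\le\chi$. Hence \eqref{eq:stat} gives
$$(n-k)F-sF'\le(1+|y_0|)sF.$$
So $e^{(1+|y_0|)s}s^{k-n}F(s)$ is non-decreasing. Letting $\chi$ increase to the indicator function of $[0,1)$, we conclude that
$$\Theta(y_0)=\lim_{s\to0}s^{k-n}\sigma(B_s(y_0))$$
exists and is finite.

\noindent{\bf Step 3: Conclusion.} If $y_0\in\spt\sigma$, then $(y_0,-1)$ is singular. For small $s$, Lemma \ref{lem:nondeg} and (1) give
$$cs^{n+2-k}\le Cs^2\sigma(B_{2As}(y_0)).$$
Thus $\Theta\ge c>0$ on $\spt\sigma$. If $\sigma\neq0$, this rules out $k>n$, since $\sigma$ is locally finite. If $k<n$, Marstrand's theorem shows that $n-k$ is an integer. As $k>2$, this proves (2).

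If $k=n$, every $y_0\in\spt\sigma$ is an atom of mass at least $c$, so $\spt\sigma$ is discrete. In \eqref{eq:stat}, take for $X$ the constant vector $y_0$ times a cut-off function that isolates this atom. This gives $|y_0|^2=0$.
\end{proof}

\subsection{A decay estimate at the Sobolev exponent}
In this subsection $k=n\ge5$, so that $\alpha=\frac{n-2}2$. We assume that $0\in\pa\O$ and $\nu(0)=-e_1$. Fix $\omega$ with
$$2<\omega<n/2.$$
The first Dirichlet eigenvalue of the hemisphere is $n-1=n^2/4-\alpha^2$. Hence there is a circular cone $\Sigma$, slightly wider than $\R^n_+$, whose spherical cap has first eigenvalue $\omega^2-\alpha^2+c_0$ with $c_0>0$. Let $\phi$ be the positive eigenfunction, extended with homogeneity zero. Then
\begin{equation}\label{eq:barrier}
-\Delta\big(|x|^{-\alpha\pm\omega}\phi\big)=c_0|x|^{-\alpha\pm\omega-2}\phi\qquad\text{in }\Sigma.
\end{equation}
The radial Hardy inequality and the eigenvalue of the cap give
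\begin{equation}\label{eq:hardy}
\int|\nabla g|^2\ge(\omega^2+c_0)\int\frac{g^2}{|x|^2}\qquad\text{for }g\in H^1_0(\Sigma).
\end{equation}
For small $\ell$, the set $B_1\cap\O/\ell$ lies in a subcone of $\Sigma$ where $\phi\ge c>0$. We define $\eta>0$ by $p\eta^{p-1}=c_0/2$.

\begin{lemma}\label{lem:decay}
Let $\ell$ be small, and let $v$ solve the equation and the boundary condition of \eqref{eq:problem} in $(\O/\ell)\times(-1,t_1]$. Suppose that $|x|^\alpha|v|\le\eta$ for $\lambda\le|x|\le\frac12$, where $\lambda>0$. Then
$$
|v|+|x||\nabla v|+|x|^2|v_t|\le C|x|^{-\alpha}\big((\lambda/|x|)^\omega+|x|^\omega\big)
$$
for $2\lambda\le|x|\le\frac14$ and $-\frac34\le t\le t_1$.
\end{lemma}

\begin{proof}
In the annulus, $v$ solves a linear equation with potential $|v|^{p-1}\le c_0/(2|x|^2)$. By \eqref{eq:barrier}, the function
$$
C\phi\,|x|^{-\alpha}\bigg(\Big(\frac\lambda{|x|}\Big)^\omega+\Big(\frac{|x|}{\sqrt{1+t}}\Big)^\omega\bigg)
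$$
is a supersolution in the part of the domain where $\lambda<|x|<\frac12$ and $\omega|x|^2<c_0(1+t)$. If $C$ is large, it dominates $|v|$ on the parabolic boundary of this set, and hence inside. Where $\omega|x|^2\ge c_0(1+t)$, it dominates $\eta|x|^{-\alpha}$. This proves the bound for $|v|$ when $\lambda\le|x|\le\frac12$ and $t\ge-\frac78$. The other bounds follow from parabolic estimates in backward cylinders of radius $|x|/2$.
\end{proof}

\section{Proof of the main theorems}

We begin with the uniform estimate.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By Lemma \ref{lem:class}, it suffices to find $\delta$ and $C$ that work for all of $P_R(M)$. If there are none, then there are $u_j\in P_R(M)$ and points $(x_j,t_j)$ with
$$d_j=\dist(x_j,\pa\O)+|u_j(x_j,t_j)|^{-1/\alpha}\to0.$$
In particular $t_j>8R^2$ for large $j$. Let $a_j\in\pa\O$ be a point closest to $x_j$, and let $z_j=(a_j,t_j)$. By \eqref{eq:mono}, $\int_0^RD(r,z_j,u_j)\frac{dr}r\le C$.

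The interval $(d_j^{1/2},d_j^{1/4})$ has logarithmic length $L_j\to\infty$. Divide it into $\lfloor\sqrt{L_j}\rfloor$ intervals of equal logarithmic length. Let $r_j$ be the geometric midpoint of the one where the integral of $D$ is smallest. Then $v_j=(u_j)_{z_j,r_j}$ is asymptotically self-similar.

By Proposition \ref{prop:class}, it is vanishing and $\mu=0$. By Lemma \ref{lem:nondeg}, the point $(0,0)$ is regular. But $r_j/d_j\to\infty$, so $|v_j(\cdot,0)|$ tends to infinity along points converging to the origin. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts (1) and (3)]
Let $z=(a,T)$ and $r_j\to0$. Since $\int_0^RD(r,z,u)\frac{dr}r<\infty$, the sequence $v_j=u_{z,r_j}$ is asymptotically self-similar. The point $(0,0)$ is singular because $a$ is a blow-up point. By Lemma \ref{lem:nondeg}, $\sigma\ne0$, and Proposition \ref{prop:class} gives (1).

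Every point $(y,-1)$ with $y\notin\Pi$ is regular, and $r_j$ is arbitrary. This gives the second limit in (3). If the first one failed, then $\|v_j(\cdot,-1)\|_{L^\infty}$ would be bounded for some sequence $r_j$. By comparison with the ODE, $v_j$ would stay bounded on a fixed time interval, where we would have $\mu=0$. This contradicts $\sigma\ne0$.
\end{proof}

It remains to treat the Sobolev exponent. We know that the energy concentrates within distance $o(\sqrt{T-t})$ of $a$. We show that its second moment about $a$ cannot decrease fast enough for this.

We use the Liouville theorem of Esteban and Lions \cite{EL}: if $-\Delta U=|U|^{4/(n-2)}U$ in $\R^n_+$, $U=0$ on $\Pi$ and $\int(|\nabla U|^2+|U|^{2n/(n-2)})<\infty$, then $U=0$. Weak solutions in this class are classical by \cite{BK}.

\begin{proof}[Proof of Theorem \ref{thm:main}, part (2)]
Suppose that $k=n\ge5$. After a translation and a rotation, $(a,T)=(0,0)$ and $\nu(0)=-e_1$. Write $u_r=u_{(0,0),r}$. Along any sequence $r\to0$, the measure $\sigma$ is a positive multiple of the Dirac mass at the origin. Consequently, as $r\to0$,
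\begin{equation}\label{eq:small}
\begin{aligned}
u_r&\to0&&\text{locally uniformly in }(\R^n\setminus\{0\})\times(-\infty,0),\\
\pa_tu_r&\to0&&\text{in }L^2_{\rm loc}(\R^n\times(-\infty,0)).
\end{aligned}
\end{equation}
The second line holds because each term on the right of $2t\pa_tu_r=\Lambda u_r-\alpha u_r-x\cdot\nabla u_r$ tends to zero in $L^2_{\rm loc}$.

Let $K>2$ be a constant to be chosen at the end. The constants $c$ and $C$ do not depend on $K$, while $C_K$ and the terms $o(\cdot)$ may.

\noindent{\bf Step 1: Choice of scales.} Let
$$S=\{(x,t):\ t<0,\ |x|\le\sqrt{-t},\ |x|^\alpha|u(x,t)|\ge\eta\}.$$
This set contains points with $t$ arbitrarily close to zero. Otherwise Lemma \ref{lem:decay}, with $\lambda\to0$, would bound $u_r$ uniformly near $(0,-\frac12)$, contrary to $0\in\spt\sigma$. By \eqref{eq:small}, $|x|=o(\sqrt{-t})$ on $S$ as $t\to0$.

For large $i$, let $t_i<0$ be the last time at which $S$ contains a point $(x_i,t_i)$ with $|x_i|\ge K^{-i}$. Put
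$$\tau_i=-t_i,\qquad b_i=t_{i+1}-t_i\ge0,\qquad\ell_i^2=\min(b_{i-1},\tau_{i+1}).$$
Then $\tau_i\to0$ and $K^{2i}\tau_i\to\infty$. We claim that along a subsequence
\begin{equation}\label{eq:select}
K^i\ell_i\to\infty\qquad\text{and}\qquad b_i\le K^4\ell_i^2.
\end{equation}

If not, there is an $L>0$ such that, for all large $i$, the inequality $K^{2i}\ell_i^2\ge L$ implies $b_i>K^4\ell_i^2$. This in turn implies $K^{2i+2}\ell_{i+1}^2\ge L$. Since $\tau_i=\sum_{j\ge i}b_j$, the sequence $K^{2i}b_{i-1}$ is unbounded, so the induction does start. Hence, for every large $i$,
$$b_i>K^4b_{i-1}\qquad\text{or}\qquad b_i>K^4\tau_{i+1}.$$
The first alternative cannot hold for all large $i$, since $b_i\to0$. If the second holds at $i$, then $b_{i+1}\le\tau_{i+1}<b_i$, so it must also hold at $i+1$. Thus eventually $\tau_{i+1}<K^{-4}\tau_i$, which contradicts $K^{2i}\tau_i\to\infty$. This proves the claim.

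Along the subsequence \eqref{eq:select}, write
$$\ell=\ell_i,\qquad\e=K^{-i}/\ell\to0,\qquad h=\sqrt\e,\qquad\theta=b_i/\ell^2\le K^4,$$
and consider
$$v(x,t)=\ell^\alpha u(\ell x,t_i+\ell^2t),\qquad-1<t\le\theta+\tfrac12.$$
The corresponding original times are later than $t_{i-1}$. Their absolute values lie between $\tau_{i+1}/2\ge\ell^2/2$ and $(K^4+2)\tau_{i+1}$. Therefore Lemma \ref{lem:decay} applies with $\lambda=K\e$. Moreover, $\iint u_t^2$ is scale invariant when $k=n$, so \eqref{eq:small} gives
\begin{equation}\label{eq:diss}
\int_{-1}^{\theta+1/2}\int_{B_{1/2}}v_t^2=o(1).
\end{equation}

\noindent{\bf Step 2: The weighted dissipation.} We show that
\begin{equation}\label{eq:wdiss}
\int_{-1/2}^{\theta+1/2}\int_{B_{2h}}(|x|^2+\e^2)v_t^2=o(\e^2).
\end{equation}
Let $\psi=|x|^2\zeta(x)\vartheta(t)$. Here $\zeta$ is a standard cut-off function, equal to one for $3K\e\le|x|\le2h$ and supported in $2K\e\le|x|\le3h$. The function $\vartheta$ vanishes for $t\le-\frac34$ and equals one for $t\ge-\frac12$.

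The derivative $g=v_t$ solves $g_t=\Delta g+p|v|^{p-1}g$ and vanishes on the boundary. Hence
$$
\frac12\frac d{dt}\int g^2\psi^2+\int|\nabla(g\psi)|^2=\int g^2\big(|\nabla\psi|^2+p|v|^{p-1}\psi^2+\psi\psi_t\big).
$$
On $\spt\psi$ we have $p|v|^{p-1}\le c_0|x|^{-2}$ and $|\psi\psi_t|\le Ch^4=C\e^2$. Also $|\nabla\psi|^2=4\psi^2/|x|^2$, except in the two annuli where $\zeta$ varies, and there $|\nabla\psi|^2\le C|x|^2$. Integrating over $(-\frac34,\theta+\frac12)$ and using \eqref{eq:hardy}, we get
$$
(\omega^2-4)\iint\frac{g^2\psi^2}{|x|^2}\le C_K\e^2\iint_{B_{1/2}}g^2+C\iint_{B_{3h}\setminus B_{2h}}|x|^2g^2.
$$
By Lemma \ref{lem:decay}, the last term is at most $C_Kh^{2\omega}=C_K\e^\omega$. Since $\omega>2$, the right-hand side is $o(\e^2)$. Using \eqref{eq:diss} in $B_{3K\e}$, we obtain \eqref{eq:wdiss}.

\noindent{\bf Step 3: The second moment almost increases.} On $B_h\cap\pa(\O/\ell)$ we have $|x\cdot\nu|\le C\ell|x|^2\le C\ell\e$ and $\nu_1\le-\frac12$. So, for a suitable constant $C_1$, the point $\xi=-C_1\ell\e e_1$ satisfies
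\begin{equation}\label{eq:sign}
(x-\xi)\cdot\nu\le0\quad\text{on }B_h\cap\pa(\O/\ell),\qquad|\xi|=o(\e).
\end{equation}
Let $\chi$ be a standard cut-off function for $B_h\subset B_{2h}$, let $\varphi=\frac12|x-\xi|^2\chi$, and define
$$\Phi(t)=\int\Big(e(v)\varphi-\frac\alpha2v^2\chi\Big)dx.$$
Multiplying the equation by $v_t\varphi$, $\nabla\varphi\cdot\nabla v$ and $v\chi$ gives
\begin{align*}
\Phi'={}&-\int v_t^2\varphi-\int\big(e(v)\Delta\varphi-\nabla v\cdot D^2\varphi\nabla v\big)-\frac12\int_{\pa(\O/\ell)}|\nabla v|^2\,\nabla\varphi\cdot\nu\\
&+\alpha\int\big(|\nabla v|^2-|v|^{p+1}\big)\chi+\alpha\int v\,\nabla v\cdot\nabla\chi.
\end{align*}
Because $k=n$,
$$ne(v)-|\nabla v|^2=\alpha\big(|\nabla v|^2-|v|^{p+1}\big),$$
so the second and the fourth terms cancel in $B_h$. The part of the boundary term in $B_h$ is non-negative by \eqref{eq:sign}. In $B_{2h}\setminus B_h$, the last four terms are bounded by $C_Kh^{2\omega}=o(\e^2)$, according to Lemma \ref{lem:decay}. Together with \eqref{eq:wdiss}, this yields
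\begin{equation}\label{eq:virial}
\Phi(t'')\ge\Phi(t')-o(\e^2)\qquad\text{for }-\tfrac12\le t'\le t''\le\theta+\tfrac12.
\end{equation}

\noindent{\bf Step 4: Conclusion.} Consider the two blow-up sequences of $u$ at scale $K^{-i}$ given by
$$
V^-_i(x,t)=\e^\alpha v(\e x,\e^2t),\qquad V^+_i(x,t)=\e^\alpha v\big(\e x,\theta+\e^2(t+5)\big).
$$
By \eqref{eq:morrey}, subsequences converge weakly in $H^1_{\rm loc}$ and strongly in $L^q_{\rm loc}$ for $q<p+1$. By \eqref{eq:diss}, the limits are stationary solutions in $\R^n_+$ vanishing on $\Pi$. They have finite energy, by \eqref{eq:morrey} with $k=n$, and so they are zero. Thus both sequences are vanishing. Let $\mu^\pm$ be their defect measures.

Since $t_i>t_{i-1}$, we have $1\le|K^ix_i|\le K$, and we may assume that $K^ix_i\to\bar x$. Since $|V_i^-(K^ix_i,0)|\ge\eta K^{-\alpha}$, the point $(\bar x,0)$ is singular for $V_i^-$. We apply Lemma \ref{lem:nondeg} with $s=1/(2A)$. It gives a smooth probability density $\vartheta^-(t)$, compactly supported in $(-\infty,0)$ and independent of $K$, with
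$$\int|x|^2\vartheta^-\,d\mu^-\ge c.$$

For $V^+_i$, the times $t>-5$ correspond to original times later than $t_{i+1}$. At these times all points with $|x|>1/K$ are therefore regular. Fix a smooth probability density $\vartheta^+(t)$ supported in $(-4,-1)$. By \eqref{eq:morrey},
$$\int|x|^2\vartheta^+\,d\mu^+\le CK^{-2}.$$

By Lemma \ref{lem:decay}, for $L\ge2K$ the region $|x|>L\e$ contributes at most $C_K(L^{2-2\omega}+\e^{\omega-1})$ to $\e^{-2}|\Phi|$. We can thus use \eqref{eq:defect} and $|\xi|=o(\e)$ to pass to the limit:
\begin{align*}
\e^{-2}\int\Phi(\e^2t)\vartheta^-(t)\,dt&\to\frac1{2n}\int|x|^2\vartheta^-\,d\mu^-,\\
\e^{-2}\int\Phi\big(\theta+\e^2(t+5)\big)\vartheta^+(t)\,dt&\to\frac1{2n}\int|x|^2\vartheta^+\,d\mu^+.
\end{align*}
Now \eqref{eq:virial} gives $c\le CK^{-2}$, which is false for large $K$. Hence $k\ne n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} M. Bazarganzadeh and E. Lindgren, \emph{Tangential touch between the free and the fixed boundary in a semilinear free boundary problem in two dimensions}, Ark. Mat. 52 (2014).
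\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, \emph{Quantization and motion law for Ginzburg--Landau vortices}, Arch. Ration. Mech. Anal. 183 (2007).
\bibitem{BK} H. Brezis and T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979).
\bibitem{DMW} M. del Pino, M. Musso and J. Wei, \emph{Geometry driven type II higher dimensional blow-up for the critical heat equation}, J. Funct. Anal. 280 (2021).
\bibitem{DFP} L. Dupaigne, A. Farina and T. Petitt, \emph{Liouville-type theorems for the Lane--Emden equation in the half-space and cones}, arXiv:2207.06049.
\bibitem{EL} M. J. Esteban and P.-L. Lions, \emph{Existence and non-existence results for semilinear elliptic problems in unbounded domains}, Proc. Roy. Soc. Edinburgh Sect. A 93 (1982).
\bibitem{FM} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. 34 (1985).
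\bibitem{FI} Y. Fujishima and K. Ishige, \emph{Blow-up set for type I blowing up solutions for a semilinear heat equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).
\bibitem{GK85} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{GK87} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987).
\bibitem{GK89} Y. Giga and R. V. Kohn, \emph{Nondegeneracy of blowup for semilinear heat equations}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999).
\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{MT} H. Miura and J. Takahashi, \emph{Blow-up of the critical norm for a supercritical semilinear heat equation}, preprint, 2022.
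\bibitem{MTZ} H. Miura, J. Takahashi and E. Zhanpeisov, \emph{Blow-up rate for the subcritical semilinear heat equation in non-convex domains}, preprint, 2025.
\bibitem{Q} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. 170 (2021).
\bibitem{WW1} K. Wang and J. Wei, \emph{Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems}, Int. Math. Res. Not. (2015).
\bibitem{WW2} K. Wang and J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, preprint, 2021.
\end{thebibliography}

\end{document}
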